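# Local mean-field limits of pair energies without integrability at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bouchitté and Mahadevan proved that pair energies with a nonnegative, radial, eventually decreasing kernel with integrable tail Γ-converge to a local functional. We extend their theorem to non-radial, sign-changing kernels with rough tails. After renormalization, we also extend it to a class of long-range kernels that need not be homogeneous. As consequences we obtain the second-order asymptotics of confined Riesz gases for all $0<s<d$, and the existence of the second-order coefficient of the minimal Riesz energy on the sphere for $0<s\le d$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be bounded and open, with $|\partial\Omega|=0$. For an even kernel $w$ and a finite set $X$, put
$$H_w(X)=\sum_{x\ne y\in X}w(x-y),\qquad \delta_X=\sum_{x\in X}\delta_x,\qquad \rho_X^\varepsilon=\varepsilon^d\sum_{x\in X}\delta_{\varepsilon x}.$$
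We take $X\subset\varepsilon^{-1}\overline\Omega$. Γ-limits refer to $\varepsilon\to0$ and to the weak\* topology of $\mathcal M_+(\overline\Omega)$. Functionals defined on the measures $\rho_X^\varepsilon$ are extended by $+\infty$.

### 1.1 Previous results

Bouchitté and Mahadevan [BM] consider $w=\ell(|x|)\ge0$ under three hypotheses:

- (H1) $\ell$ is lower semicontinuous and $\ell(0)>0$;
- (H2) $\ell$ is finite and decreases to $0$ at large distances;
- (H3) $w$ is integrable at infinity.

They prove that $\rho_X^\varepsilon\mapsto\varepsilon^dH_w(X)$ Γ-converges to $u\,dx\mapsto\int_\Omega f(u)$. Here $f$ is convex, grows at least quadratically, and satisfies $f(0)=f'(0_+)=0$. They also note that for $w=|x|^{-s}$ with $s<d$ the limit is infinite except at $0$.

The best related results known to me are the following.

- **Integrable tails.** Scale-invariant short-range energies are treated in [HSV]. Thermodynamic limits for superstable kernels are classical [R]. Jex, Lewin and Madsen [JLM] prove a quantitative local density approximation for superstable kernels that are $O(|x|^{-s})$ at infinity, with $s>d$.
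- **Long-range Riesz kernels.** Petrache and Serfaty [PS] obtain the second-order term of the confined gas for $d-2\le s<d$ and regular equilibrium densities. The whole range $0<s<d$ is known on flat tori [HSSS] and for the problem with prescribed one-body density, the uniform electron gas [CP1]. These problems have been identified with jellium in a container only for $s\ge d-2$; see [CP2, LLS2] and the survey [Le].
- **Spheres and homogeneous manifolds.** For $0<s<d$, the second term of the minimal energy is known to lie between two negative multiples of $N^{1+s/d}$; see [BGHM] and its references. Existence of the coefficient on the sphere was conjectured in [KS, BHS]. For $s=d=2$, [St] gives the conjectured upper bound.

### 1.2 The main theorem

Let $Q_L=[-L/2,L/2)^d$. For a function $\phi$ and a finite signed measure $\nu$, set
$$\|\phi\|_W=\sum_{j\in\mathbb Z^d}\sup_{j+[-1,1]^d}|\phi|,\qquad \mathcal N(\nu)=\sum_{j\in\mathbb Z^d}|\nu|(j+Q_1)^2,\qquad \mathcal N(X)=\mathcal N(\delta_X).$$
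We consider kernels $w=v+g$ satisfying the following hypotheses.

**(Hv)** The function $v:\mathbb R^d\to(-\infty,\infty]$ is even and Borel, $\|v_-\|_W<\infty$, and $\int_{|x|\ge r_0}v_+<\infty$ for some $r_0>0$. Moreover $v$ is superstable: for some $A,A'>0$ and all finite $X$,
$$H_v(X)\ge A\,\mathcal N(X)-A'\#X.$$

**(Hg)** We have $g(x)=\int\exp(2\pi ik\cdot x)\hat g(k)\,dk$. The function $\hat g:\mathbb R^d\to[0,\infty]$ is even, integrable, continuous, finite off the origin, and $O(|k|^{-d-1})$ at infinity. For all $k$ and $r>0$,
$$\frac1{|B_r|}\int_{B(k,r)}\hat g\le C(1+\hat g(k)).\tag{1}$$

Put $a=\hat g(0)\in[0,\infty]$. The long-range case is $a=\infty$.

Write $\|\nu\|_g^2=\iint g(x-y)\,d\nu\,d\nu=\int\hat g\,|\hat\nu|^2$. For a finite background measure $b$, define
$$J_g(X,b)=H_{v+g}(X)-2\sum_{x\in X}g*b(x)+\|b\|_g^2=H_v(X)+\|\delta_X-b\|_g^2-g(0)\#X.$$
Fix uniformly bounded Borel functions $\mu_\varepsilon\ge0$ that vanish outside $\Omega$ and converge to $\mu$ in $L^1$. Put
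$$b_\varepsilon(x)=\mu_\varepsilon(\varepsilon x),\qquad F_\varepsilon(\rho_X^\varepsilon)=\varepsilon^dJ_g(X,b_\varepsilon).$$
If $g=0$ or $\mu_\varepsilon=0$, this is the functional $\varepsilon^dH_w$ of [BM].

For a kernel satisfying (Hv), define
$$f_v(t)=\inf\Big\{\liminf_n L_n^{-d}H_v(P_n):\ L_n\to\infty,\ P_n\subset Q_{L_n},\ L_n^{-d}\#P_n\to t\Big\}.$$
A *window* is a function $\chi\in C_c^\infty(\operatorname{int}Q_1)$ with $0\le\chi\le1$ and $\kappa=\int\chi^2>0$. Given a window and $L\ge1$, set
$$h(x)=\kappa^{-1}\!\int\chi(z)\chi(z+x)\,dz,\qquad g_L=g\,h(\cdot/L),\qquad a_L=\int g_L,$$
$$e_L(t)=f_{v+g_L}(t)-a_Lt^2.$$

**Theorem 1.** *Assume (Hv) and (Hg). If $a=\infty$, assume also that $\int_{|x|\ge r}v_+<\infty$ for every $r>0$.*

*(i) The limit $e(t)=\lim_{L\to\infty}e_L(t)$ exists for all $t\ge0$ and is independent of the window. It satisfies $e(t)\ge At^2-(A'+g(0))t$. If $a<\infty$, then $e(t)+at^2$ is convex and lower semicontinuous. If $a=\infty$, then $e$ is finite and continuous.*

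*(ii) The functionals $F_\varepsilon$ are equicoercive and Γ-converge to*
$$F(\rho)=\int_\Omega e(u)\,dx+a\int_\Omega(u-\mu)^2dx\qquad\text{for }\rho=u\,dx,\ u\in L^2(\Omega),$$
*with $F=+\infty$ otherwise and the convention $\infty\cdot0=0$.*

*(iii) Let $a=\infty$ and $\int\mu>0$. The limit $\lim_\varepsilon(\inf F_\varepsilon)=\int_\Omega e(\mu)$ is unchanged if one imposes $\#X=\int b_\varepsilon$, when these are integers. It is also unchanged if one minimizes $\varepsilon^d\,\mathbb EJ_g(Z,b_\varepsilon)$ over random sets $Z$ with intensity $\mathbb E\delta_Z=b_\varepsilon$.*

**Relation to [BM].** A kernel $v\ge0$ that is bounded away from $0$ near the origin is superstable: subdivide the unit cubes and use Cauchy–Schwarz. So the case $g=0$, together with Remark 6, contains the theorem of [BM]. It needs no radial symmetry, sign condition or semicontinuity, and no pointwise bound on the repulsive tail.

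**Examples violating (H3).** Let $0<s\le d$, and let
$$w(x)=\int_0^\infty\exp(-\pi\alpha|x|^2)\,\varphi(\alpha)\,d\alpha\tag{2}$$
be finite for $x\neq0$, with $\varphi\ge0$ and $\varphi\asymp\alpha^{s/2-1}$ on $(0,2)$. Let $g$ be the part $\alpha<1$ and $v$ the part $\alpha>1$.

Then $v>0$ is radially decreasing, and $v$ and $\hat g$ have Gaussian decay. The function $1+\hat g$ is comparable to $1+|k|^{s-d}$ if $s<d$, and to $1+\log_+(1/|k|)$ if $s=d$. Both satisfy (1), as one sees by separating the cases $r\le|k|/2$ and $r>|k|/2$. Hence Theorem 1 applies with $a=\infty$.

This class contains $|x|^{-s}$, for which $\varphi=\pi^{s/2}\alpha^{s/2-1}/\Gamma(s/2)$. It also contains $(1+|x|^2)^{-s/2}$ and kernels asymptotic to no power. One may add to $v$ any stable Lennard-Jones potential with integrable tail.

### 1.3 Riesz energies

Let $w=|x|^{-s}$, split as above. For $0<s<d$, put $C_{s,d}=e(1)-\int v$.

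**Corollary 2.** *Let $0<s<d$. Let $\mu$ be a bounded probability density vanishing outside $\Omega$, and let $I(\mu)=\int\mu\,(w*\mu)$.*

*(a) With or without the constraint $\#S=N$,*
$$\inf_{S\subset\overline\Omega}\Big\{H_w(S)-2N\sum_{x\in S}w*\mu(x)+N^2I(\mu)\Big\}=\Big(C_{s,d}\int\mu^{1+s/d}+o(1)\Big)N^{1+s/d}.$$

*(b) Let $U:\mathbb R^d\to(-\infty,\infty]$ be Borel and tend to $+\infty$ at infinity. Suppose that $\mu$ is its equilibrium density: for some constant $c$, the function $\zeta=2w*\mu+U-c$ is nonnegative and vanishes $\mu$-a.e. Then*
$$\inf_{\#S=N}\Big\{H_w(S)+N\sum_{x\in S}U(x)\Big\}=N^2\Big(I(\mu)+\int U\mu\Big)+\Big(C_{s,d}\int\mu^{1+s/d}+o(1)\Big)N^{1+s/d}.$$

**Corollary 3.** *Let $\Sigma\subset\mathbb R^{d'}$ be a compact smooth $d$-dimensional submanifold of volume $\omega$ on which a group of Euclidean isometries acts transitively, for example $\mathbb S^d$. Let $\mathcal E_s(N)$ be the minimum of $H_w$ over $N$-point subsets of $\Sigma$. For $0<s<d$,*
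$$\mathcal E_s(N)=\frac{N^2}{\omega^2}\iint_{\Sigma\times\Sigma}\frac{dx\,dy}{|x-y|^{s}}+\big(C_{s,d}\,\omega^{-s/d}+o(1)\big)N^{1+s/d}.$$
*For $s=d$ there is a constant $C_\Sigma$ such that, with $B_1$ the unit ball of $\mathbb R^d$,*
$$\mathcal E_d(N)=\frac{|B_1|}{\omega}N^2\log N+(C_\Sigma+o(1))N^2.$$

A lattice of covolume one is *universally optimal* if it minimizes the energy per point among periodic configurations of density one, for every completely monotone function of the squared distance.

**Corollary 4.** *If $\Lambda\subset\mathbb R^d$ is universally optimal, then $C_{s,d}=\zeta_\Lambda(s)$ for $0<s<d$. Here $\zeta_\Lambda$ is the analytic continuation of $\sum_{x\in\Lambda\setminus0}|x|^{-s}$.*

The hypothesis holds for $E_8$ and the Leech lattice [CKMRV]. For the triangular lattice it is the main claim of the preprint [O]. Granting that claim, Corollaries 3 and 4 give the conjectured expansion $N^2-1.106\ldots N^{3/2}+o(N^{3/2})$ for Thomson's problem on $\mathbb S^2$. No proof below uses [O].

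**What is new.** To my knowledge, the following are new:

- Theorem 1 for rough tails and for non-homogeneous long-range kernels;
- Corollary 2 for $0<s<d-2$, and for merely bounded densities;
- Corollary 3 for $d\ge2$.

I do not treat hard cores when $a=\infty$, unbounded backgrounds, or exponents $s\le0$.

**Method.** For the lower bound we pass to the limit in the structure factor, and then truncate the kernel by dominated convergence. For the upper bound we thin independent blocks smoothly and refill them to the exact background density. This replaces the electrostatic screening of [PS].

Several ingredients are borrowed. Corridors between blocks are classical [R], and averaging over sliding windows goes back to [CLY]. Independent blocks of prescribed density and a fluid layer around them appear in [LLS1, LLS2]. The refilling uses Matérn's hard-core process.

## 2. Preliminaries

Positive definite kernels are always taken real and continuous. Young's inequality on $\mathbb Z^d$ gives
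$$\iint|\phi(x-y)|\,d|\nu|\,d|\nu|\le\|\phi\|_W\mathcal N(\nu),\qquad\|\phi*\nu\|_2^2\le\|\phi\|_W^2\,\mathcal N(\nu).\tag{3}$$
For every $j$ we have $\int\exp(-\pi|k-j|^2)|\hat\nu|^2dk\le\iint\exp(-\pi|x-y|^2)\,d|\nu|\,d|\nu|$. Hence
$$\int|\phi|\,|\hat\nu|^2\le C\|\phi\|_W\mathcal N(\nu).\tag{4}$$

For $X\subset\varepsilon^{-1}\overline\Omega$, Cauchy–Schwarz gives $(\varepsilon^d\#X)^2\le C\varepsilon^d\mathcal N(X)$. Also $J_g\ge A\mathcal N(X)-(A'+g(0))\#X$. Therefore
$$1+(\varepsilon^d\#X)^2+\varepsilon^d\mathcal N(\delta_X+b_\varepsilon)\le C\big(\varepsilon^dJ_g(X,b_\varepsilon)+C_0\big).\tag{5}$$
This holds for any positive definite $g$, with constants depending on $g$ only through a bound on $g(0)$. It proves equicoercivity.

Suppose that $\varepsilon^d\mathcal N(X_\varepsilon)$ is bounded and $\rho^\varepsilon_{X_\varepsilon}\rightharpoonup\rho$. Let $\phi$ be even with $\|\phi\|_W<\infty$. By (3), the functions $(\phi*\delta_{X_\varepsilon})(\cdot/\varepsilon)$ are bounded in $L^2$, and they converge to $(\int\phi)\rho$ in distributions. Thus $\rho=u\,dx$ with $u\in L^2$. Since $\mu_\varepsilon\to\mu$ in $L^2$,
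$$\varepsilon^d\sum_{x\in X_\varepsilon}\phi*b_\varepsilon(x)\to\int\phi\int u\mu,\qquad \varepsilon^d\int b_\varepsilon\,(\phi*b_\varepsilon)\to\int\phi\int\mu^2.\tag{6}$$

Finally, $g_L(0)=g(0)$ and $\hat g_L=\hat g*K_L$, where $K_L=L^d\hat h(L\,\cdot)$. The function $\hat h=|\hat\chi|^2/\kappa$ is a Schwartz probability density. So $g_L$ is positive definite and $\hat g_L$ is bounded and continuous. We claim that
$$\hat g_L(k)\le C\big(\hat g(k)+(1+|k|)^{-d-1}\big)\quad\text{uniformly in }L\ge1,\tag{7}$$
$$\hat g_{L_n}(k_n)\to\hat g(k)\quad\text{whenever }L_n\to\infty,\ k_n\to k.\tag{8}$$
For $|k|\le2$, (7) follows from (1) and the bound $\hat h\le C\sum_{j\ge0}2^{-j}|B_{2^j}|^{-1}1_{B_{2^j}}$. For $|k|>2$, split $\int\hat g(k-q)K_L(q)\,dq$ at $|q|=|k|/2$. Then use the decay of $\hat g$ and the bound $K_L(q)\le CL^{-1}|q|^{-d-1}$. The latter bound and the continuity of $\hat g$ give (8).

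In particular $\|\hat g_L\|_W<\infty$ and $a_L\to a$. If $a<\infty$, dominated convergence also gives $\|\hat g_L-\hat g\|_W\to0$.

## 3. The case $a<\infty$

**Proposition 5.** *Under (Hv), the function $f=f_v$ is convex and lower semicontinuous, with $f(0)=0$ and $f(t)\ge At^2-A't$. The functionals $\varepsilon^dH_v$ Γ-converge to $\int_\Omega f(u)$ on $L^2$ densities, and to $+\infty$ elsewhere.*

*Proof.* Lower semicontinuity follows by a diagonal argument. The lower bound on $f$ follows from superstability and Cauchy–Schwarz. The empty set then gives $f(0)=0$.

*Lower bound.* Let $\rho^\varepsilon_{X_\varepsilon}\rightharpoonup\rho$ with bounded energy. Fix $\delta\in(0,1)$, and put $L=\delta/\varepsilon$ and $T(x)=\prod_i(1-|x_i|)_+$. The set of $z$ such that $x,y\in z+Q_L$ has measure $L^dT((x-y)/L)$. So (3) gives
$$\varepsilon^dH_v(X_\varepsilon)\ge\int L^{-d}H_v\big(X_\varepsilon\cap(y/\varepsilon+Q_L)\big)\,dy-\|v_-(1-T(\cdot/L))\|_W\,\varepsilon^d\mathcal N(X_\varepsilon).$$
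The last term tends to $0$, by (5) and dominated convergence.

The integrand is uniformly bounded below and vanishes outside a bounded set. For a.e. $y$, the density of points in the cube $y/\varepsilon+Q_L$ tends to $u_\delta(y)=\delta^{-d}\rho(y+Q_\delta)$. Fatou's lemma and the definition of $f$ give
$$\liminf\varepsilon^dH_v(X_\varepsilon)\ge\int f(u_\delta).$$
Hence $(u_\delta)$ is bounded in $L^2$, so $\rho=u\,dx$ with $u\in L^2$. As $\delta\to0$ we have $u_\delta\to u$ a.e., and Fatou's lemma gives the lower bound $\int f(u)$.

*Upper bound.* Let $F^+$ be the upper Γ-limit, which is lower semicontinuous. Take disjoint closed cubes $D_1,\dots,D_n\subset\Omega$, a number $\eta\in(0,1]$, and finite sets $P_i\subset Q_{L_i}$ with $L_i\ge L$. Put $\tau_i=L_i^{-d}\#P_i$.

Fill $D_i/\varepsilon$, up to a boundary layer, with a grid of tiles $z+Q_{(1+2\eta)L_i}$. In each tile place $z+\xi+P_i$, where the shifts $\xi$ are independent and uniform in $Q_{\eta L_i}$.

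Points in different tiles are at distance at least $\eta L$, and the intensity is at most $\eta^{-d}\max\tau_i$. Choosing a realization whose energy is at most the mean, we get
$$F^+\Big(\sum_i\frac{\tau_i1_{D_i}}{(1+2\eta)^d}\Big)\le\sum_i\frac{|D_i|\,H_v(P_i)}{(1+2\eta)^dL_i^d}+|\Omega|\,\eta^{-d}\max_i\tau_i^2\int_{|x|\ge\eta L}v_+.\tag{9}$$
Let the $P_i$ run through optimal sequences for $f(t_i)$, so that $L\to\infty$. Then let $\eta\to0$. This gives
$$F^+\Big(\sum t_i1_{D_i}\Big)\le\sum|D_i|f(t_i).$$

Such step functions, with two values $t_1,t_2$ in proportions tending to $\theta$ and $1-\theta$, can be made to converge weakly to the constant $\theta t_1+(1-\theta)t_2$. Comparing with the lower bound shows that $f$ is convex.

For general $u$, take $t_i$ to be the mean of $u$ on small cubes $D_i$ that exhaust $\Omega$. Jensen's inequality and lower semicontinuity give $F^+(u)\le\int f(u)$. ∎

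By Proposition 5 and (5), whenever $c_0+c_1t\le f_v(t)$ for all $t\ge0$, we have
$$H_v(X)\ge c_1\#X+(c_0|\Omega|-o(1))\varepsilon^{-d}\quad\text{uniformly in }X\subset\varepsilon^{-1}\overline\Omega.\tag{10}$$

**Remark 6.** Let $v\ge0$. Passing to random subsets gives $f(\theta t)\le\theta^2f(t)$ for $0<\theta<1$. Taking one point, $\eta=1$ and $L=r_0$ in (9) gives $f((3r_0)^{-d})<\infty$. Hence $f'(0_+)=0$.

For $v\ge0$ one may even drop superstability. Either $f$ grows at least quadratically and the proof above is unchanged, or $f\equiv0$ and (9) shows that the Γ-limit is zero. So for nonnegative Borel kernels, (H3) alone implies that the Γ-limit exists.

**Lemma 7.** *Let $\gamma$ be positive definite with $\|\gamma\|_W<\infty$, and put $e^\gamma(t)=f_{v+\gamma}(t)-t^2\int\gamma$. Then $\varepsilon^dJ_\gamma(\cdot,b_\varepsilon)$ Γ-converges to*
$$\int_\Omega e^\gamma(u)+\Big(\int\gamma\Big)\int_\Omega(u-\mu)^2$$
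*on $L^2$ densities, and to $+\infty$ elsewhere. Moreover $e^\gamma(t)\ge At^2-(A'+\gamma(0))t$.*

*Proof.* Since $H_\gamma(X)\ge-\gamma(0)\#X$, the kernel $v+\gamma$ satisfies (Hv). Apply Proposition 5 to it, and use (5) and (6) for the background terms.

For the last claim, take $\Omega$ to be the unit cube and $u=\mu_\varepsilon=t$. Along a recovery sequence, the inequality $J_\gamma\ge H_v-\gamma(0)\#X$ gives $e^\gamma(t)\ge f_v(t)-\gamma(0)t$. ∎

Note that $e_L=e^{g_L}$.

*Proof of Theorem 1 for $a<\infty$.* Let $F^L_\varepsilon$ be the functional with $g_L$ in place of $g$. By (4), (5) and $\|\hat g_L-\hat g\|_W\to0$, there are $\delta_L\to0$ such that
$$(1-\delta_L)(F_\varepsilon+C_0)\le F_\varepsilon^L+C_0\le(1+\delta_L)(F_\varepsilon+C_0).$$
These inequalities pass to the lower and upper Γ-limits. So $F_\varepsilon$ Γ-converges to the limit, as $L\to\infty$, of the functionals given by Lemma 7.

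Apply this to the unit cube with $\mu_\varepsilon=0$ and $u=t$. It shows that $f_{v+g_L}$ converges to a function $f$, with error $o(1)(f+C_0)$ uniformly in $t$. Hence $f$ is convex and lower semicontinuous, and $\int f_{v+g_L}(u)\to\int f(u)$ for every $u$. Statements (i) and (ii) follow with $e=f-at^2$. ∎

## 4. The case $a=\infty$

### 4.1 The lower bound

**Lemma 8.** *Let $\gamma_n$ be positive definite kernels with $\hat\gamma_n\in L^1$. Assume that $\gamma_n(0)\to g(0)$, and that $\liminf\hat\gamma_n(k_n)\ge\hat g(k)$ whenever $k_n\to k$. Suppose that $\varepsilon_n\to0$ and*
$$\varepsilon_n^dJ_{\gamma_n}(X_n,b_{\varepsilon_n})\to E<\infty.$$
*Then $\rho_{X_n}^{\varepsilon_n}\rightharpoonup\mu\,dx$, and $E\ge\limsup_L\int_\Omega e_L(\mu)$ for every window.*

*Proof.* Put $\nu_n=\delta_{X_n}-b_{\varepsilon_n}$ and $\sigma_n=\varepsilon_n^d|\hat\nu_n|^2dk$. By (4) and (5), the masses of the $\sigma_n$ on unit cubes are uniformly bounded. Every subsequence has a further subsequence along which
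$$\rho_{X_n}^{\varepsilon_n}\rightharpoonup u\,dx,\qquad\sigma_n\to\sigma\text{ vaguely},\qquad\varepsilon_n^d\big(H_v(X_n)-g(0)\#X_n\big)\to E_0\in\mathbb R.$$

If $\phi\in C_c$ and $0\le\phi\le\hat g$, then $\sup(\phi-\hat\gamma_n)_+\to0$ by compactness. Thus $E\ge E_0+\int\phi\,d\sigma$. Letting $\phi\uparrow\hat g$ gives
$$E\ge E_0+\int\hat g\,d\sigma.$$
So the right side of (7) is $\sigma$-integrable. By (8) and dominated convergence, $\int\hat g_L\,d\sigma\to\int\hat g\,d\sigma$.

For fixed $L$, the function $\hat g_L$ is continuous with $\|\hat g_L\|_W<\infty$. Hence $\int\hat g_L\,d\sigma_n\to\int\hat g_L\,d\sigma$, and Lemma 7 gives
$$E_0+\int\hat g_L\,d\sigma=\lim_n\varepsilon_n^dJ_{g_L}(X_n,b_{\varepsilon_n})\ge\int_\Omega e_L(u)+a_L\int_\Omega(u-\mu)^2.$$
Now let $L\to\infty$. The $e_L$ are uniformly bounded below and $a_L\to\infty$. So $u=\mu$, and both claims follow. ∎

### 4.2 Thinning and refilling

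Fix $M\ge1+\sup_\varepsilon\sup\mu_\varepsilon$, and fix $r\in(0,1]$ with $4M|B_r|\le1$. Put
$$v_r=v_+1_{\{|x|\ge r\}}\in L^1,\qquad\psi=v_-+1_{\{|x|\le4r\}}.$$
In §§4.2–4.3, the constants $C$ depend only on $d$, $v$, $g(0)$ and $M$.

**Lemma 9.** *Let $X$ be finite, and let $m:\mathbb R^d\to[0,M]$ be Borel with bounded support. Suppose that*
$$0\le\theta(x)\le1-\int_{B(x,r)}m\qquad\text{for }x\in X.$$
*Then there is a random finite set $Z$ with $\mathbb E\delta_Z=\theta\delta_X+m$ and*
$$\mathbb E\big[H_v(Z)+\|\delta_Z-\theta\delta_X-m\|_g^2\big]\le H_v(X)+C\Big(\int m+\sum_{x\in X}v_r*m(x)+\sum_{x,y\in X}(1-\theta(x))\psi(x-y)\Big).\tag{11}$$
*The same bound holds with $g_L$ in place of $g$.*

*Proof.* Let $\Pi$ be a Poisson process of intensity $2m$. Give the points of $\Pi$ and of $X$ independent uniform marks in $[0,1]$.

Let $Y$ consist of those $y\in\Pi$ that have no other point of $\Pi$ in $B(y,r)$ and whose mark is at most $\frac12\exp(2\int_{B(y,r)}m)$. This threshold is less than $1$. By Mecke's formula, $Y$ has intensity $m$. Its pair density is at most $4m(y)m(y')$, vanishes for $|y-y'|<r$, and equals $m(y)m(y')$ for $|y-y'|>2r$.

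Put $p(x)=\mathbb P(Y\cap B(x,r)=\emptyset)$, so that $p(x)\ge1-\int_{B(x,r)}m\ge\theta(x)$. Let $X'$ consist of those $x\in X$ with $Y\cap B(x,r)=\emptyset$ and mark at most $\theta(x)/p(x)$. Then $Z=X'\cup Y$ has the required intensity.

Deleting a pair raises the energy by at most its negative part. Hence
$$\mathbb EH_v(X')\le H_v(X)+2\sum_{x\ne y}(1-\theta(x))v_-(x-y).$$
Every pair in $Z$ containing a point of $Y$ has length at least $r$. Such pairs therefore contribute at most $2\sum_xv_r*m(x)+4M\|v_r\|_1\int m$ in expectation.

The covariance of $1_{x\in X'}$ and $1_{y\in X'}$ is at most $1-\theta(x)$ in absolute value, and it vanishes for $|x-y|>4r$. Since $|g|\le g(0)$,
$$\mathbb E\|\delta_{X'}-\theta\delta_X\|_g^2\le g(0)\sum_{x,y\in X,\ |x-y|\le4r}(1-\theta(x)).$$
The bounds on the pair density give
$$\mathbb E\|\delta_Y-m\|_g^2\le g(0)(1+3M|B_{2r}|)\int m.$$
These estimates prove (11). They apply equally to $g_L$. ∎

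Take $X=\emptyset$ and $m=t1_{Q_{1/\varepsilon}}$ with $0\le t\le M$. Then
$$\varepsilon^d\,\mathbb EH_{v+g_L}(Z)\le Ct+a_Lt^2+o(1).$$
Take expectations in (10) for the kernel $v+g_L$, and optimize over affine minorants. This gives $e_L(t)\le Ct$. With Lemma 7, we obtain
$$|e_L(t)|\le Ct\qquad(0\le t\le M)\tag{12}$$
for all $L$ and all windows. Since $M$ is arbitrary, $f_{v+g_L}$ is finite. It is also convex and lower semicontinuous, so $e_L$ is continuous.

### 4.3 The upper bound

For $0<\eta\le\frac12$, fix a window $\chi^\eta$ with $\chi^\eta\le1-\eta$ and $\kappa\ge1-3\eta$. Then $\int_{Q_1}(1-\chi^\eta)\le3\eta$.

**Proposition 10.** *Use the window $\chi=\chi^\eta$. There is $L_0$, independent of $\Omega$, such that for $L\ge L_0$ there are random sets $Z_\varepsilon$ of intensity $b_\varepsilon$ with*
$$\limsup_{\varepsilon\to0}\varepsilon^d\,\mathbb EJ_g(Z_\varepsilon,b_\varepsilon)\le\int_\Omega e_L(\mu)+C\eta|\Omega|.$$
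*The covariance measure $\mathbb E[\delta_{Z_\varepsilon}\otimes\delta_{Z_\varepsilon}]-b_\varepsilon\otimes b_\varepsilon$ is supported in $\{|x-y|\le\sqrt dL+4\}$. For small $\varepsilon$, its total variation is at most $CL^d|\Omega|\varepsilon^{-d}$.*

Since the intensity is $b_\varepsilon$, we have $Z_\varepsilon\subset\Omega/\varepsilon$ almost surely.

*Proof.* Put $\chi_L=\chi(\cdot/L)$ and $D=\{\chi_L>0\}$. The distance from $D$ to the complement of $Q_L$ is $cL$, with $c=c(\chi)>0$. Choose $L_0\ge\max(1,1/c)$ so that for $L\ge L_0$,
$$\|\nabla\chi_L\|_\infty\le\eta,\qquad\|v_-(1-h(\cdot/L))\|_W\le\eta,\qquad\int_{|x|\ge cL}(v_++\psi)\le\eta.\tag{13}$$

**Step 1: one block.** Let $2\eta\le t\le M-1$. For $P\subset Q_R$, put
$$V=(R+L)^d,\qquad\tau=\#P/V,\qquad\beta=V^{-1}H_{g_L}(P)+g(0)\tau-a_L\tau^2.$$
By the definition of $f_{v+g_L}(t)$, we can choose $R$ and $P$ so that
$$L^d|\tau-t|\le\eta^3,\qquad V^{-1}H_v(P)+\beta\le e_L(t)+g(0)t+\eta.\tag{14}$$
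In particular $\eta\le\tau\le M$.

Let $X=(P+\xi)\cap D$, where $\xi$ is uniform in $Q_{R+L}$. Then $X$ has intensity $\tau1_D$, and for $\Phi\ge0$,
$$\mathbb E\sum_{x,y\in X}\Phi(x,y)=V^{-1}\sum_{p,q\in P}\int_{D\cap(D+p-q)}\Phi(z,z+q-p)\,dz.\tag{15}$$
Since $\|\chi_L\|_g^2=\kappa L^da_L$, this gives
$$\mathbb E\|\chi_L(\delta_X-\tau)\|_g^2=\kappa L^d\beta.\tag{16}$$
In particular $\beta\ge0$. So (12), (14) and superstability give $\beta\le C$ and $\mathcal N(P)\le CV$. By (15) and (3), for nonnegative $\phi_1,\phi_2$,
$$\mathbb E\sum_{x,y\in X}\phi_1(x)\phi_2(x-y)\le C\|\phi_2\|_W\int_D\phi_1.\tag{17}$$
Finally, $\kappa h(x/L)\le L^{-d}|D\cap(D+x)|\le1$. Therefore (15), (3) and (13) give
$$\mathbb EH_v(X)\le L^d\big(V^{-1}H_v(P)+C\eta\big).\tag{18}$$

**Step 2: assembling the blocks.** Write $b=b_\varepsilon$ and tile $\mathbb R^d$ by translates $Q$ of $Q_L$. Let $t_Q$ be the mean of $b$ on $Q$, and let $\bar b=\sum t_Q1_Q$. Then $\bar b(\cdot/\varepsilon)\to\mu$ in $L^1$ and $\varepsilon^d\|b-\bar b\|_1\to0$.

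Call $Q$ *good* if $t_Q\ge2\eta$ and $\int_Q|b-t_Q|\le\eta^3$, and *bad* otherwise. The tiles meeting $\Omega/\varepsilon$ have total volume $(|\Omega|+o(1))\varepsilon^{-d}$. Those violating the second condition have total volume $o(\varepsilon^{-d})$. So for small $\varepsilon$,
$$\sum_{Q\text{ bad}}\int_Qb\le3\eta|\Omega|\varepsilon^{-d}.\tag{19}$$

In each good tile, place an independent block $X_Q$ from Step 1 with $t=t_Q$. Denote its parameters by $\tau_Q,\beta_Q$, and its translated window by $\chi_Q$. On this tile put
$$\theta=\min(\chi_Q,b/\tau_Q),\qquad m=b-\theta\tau_Q.$$
On bad tiles put $\theta=0$ and $m=b$.

On a good tile we have $\int_Q|b-\tau_Q|\le2\eta^3$ and $\tau_Q\ge\eta$. Hence
$$\int_Q(\chi_Q-\theta)\le2\eta^2,\qquad0\le m\le|b-\tau_Q|+M(1-\chi_Q).\tag{20}$$
With (19), this gives $\int m\le C\eta|\Omega|\varepsilon^{-d}$.

If $x\in X_Q$, then $B(x,r)\subset Q$. By (13), (20) and $1-\chi_Q\ge\eta$,
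$$\int_{B(x,r)}m\le2\eta^3+\tfrac14\big(1-\chi_Q(x)+\eta\big)\le1-\chi_Q(x)\le1-\theta(x).$$
We may therefore apply Lemma 9 conditionally on $X=\bigcup X_Q$. The resulting set $Z$ has intensity exactly $b$.

**Step 3: the energy.** By conditioning on $X$ and using the independence of the centered blocks,
$$\mathbb E\|\delta_Z-b\|_g^2=\mathbb E\|\delta_Z-\theta\delta_X-m\|_g^2+\sum_{Q\text{ good}}\mathbb E\|\theta(\delta_{X_Q}-\tau_Q1_Q)\|_g^2.$$
Thus the long-range interaction between blocks vanishes in expectation.

By (20) and (17) with $\phi_2=1_{Q_{2L}}$,
$$\mathbb E\|(\chi_Q-\theta)(\delta_{X_Q}-\tau_Q1_Q)\|_g^2\le\mathbb E\|(\chi_Q-\theta)\delta_{X_Q}\|_g^2\le CL^d\eta^2.$$
Together with (16) and Minkowski's inequality, this gives
$$\mathbb E\|\theta(\delta_{X_Q}-\tau_Q1_Q)\|_g^2\le L^d(\beta_Q+C\eta).\tag{21}$$

Now take expectations in (11). The intensity of $X$ is at most $M$, and we have the following bounds.

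- Pairs from different tiles contribute at most $C\eta|\Omega|\varepsilon^{-d}$ to $H_v(X)$ and to the $\psi$-sum, by independence and (13).
- Pairs within a tile $Q$ contribute at most $C\int_Q(1-\theta)\le C\eta L^d$ to the $\psi$-sum, by (17) and (20).
- $\mathbb E\sum_xv_r*m(x)\le M\|v_r\|_1\int m$.

Combining these with (14), (18) and (21) yields
$$\mathbb EJ_g(Z,b)\le\sum_{Q\text{ good}}L^d\big(e_L(t_Q)+g(0)t_Q\big)-g(0)\int b+C\eta|\Omega|\varepsilon^{-d}.$$
By (12) and (19), the right side is at most $\int e_L(\bar b)+C\eta|\Omega|\varepsilon^{-d}$. Since $e_L$ is continuous, $\varepsilon^d\int e_L(\bar b)\to\int_\Omega e_L(\mu)$. This proves the energy bound.

**Step 4: the covariance.** The functions $m$, $\theta$ and $p$ are deterministic. The restriction of $Z$ to a set therefore depends only on the marked blocks whose tiles meet it, and on the marked Poisson points within distance $2r$ of it. This gives the claim about the support.

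The energy bound, (12) and superstability give $\mathbb E\mathcal N(Z)\le C|\Omega|\varepsilon^{-d}$. Then (3) bounds the total variation. ∎

### 4.4 Fixing the number of points

The next lemma holds in any ambient dimension. It uses only that $H_v(X)\ge-A'\#X$ and that $g$ is positive definite.

**Lemma 11.** *Consider a sequence of measures $b$ of integer mass $N\to\infty$ with $\|b\|_g=o(N)$. Choose $\lambda\to0^+$ with $\lambda^2N\to\infty$ and $\lambda^2\|b\|_g^2=o(N)$. Suppose that $Z$ has intensity $(1+\lambda)b$, that $\operatorname{Var}\#Z=O(N)$, and that*
$$\mathbb EJ_g(Z,(1+\lambda)b)\le(E+o(1))N.$$
*Then any set of full $b$-measure contains an $N$-point set $X'$ with $J_g(X',b)\le(E+o(1))N$.*

*Proof.* By Chebyshev's inequality, $N\le\#Z\le(1+2\lambda)N$ with probability tending to one. The variable $J_g+(A'+g(0))\#Z$ is nonnegative. So some realization $X$ in this event lies in the given set and satisfies $J_g(X,(1+\lambda)b)\le(E+o(1))N$. In particular, $H_v(X)$ and $\|\delta_X-(1+\lambda)b\|_g^2$ are $O(N)$.

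Remove a uniformly random subset $Y$ of $\#X-N$ points. Then $\mathbb EH_v(X\setminus Y)=(1-O(\lambda))H_v(X)$, and
$$\mathbb E\|\delta_Y\|_g^2\le2\lambda Ng(0)+4\lambda^2\|\delta_X\|_g^2=o(N).$$
Also $\|\lambda b\|_g^2=o(N)$. Minkowski's inequality now gives $\mathbb EJ_g(X\setminus Y,b)\le(E+o(1))N$. ∎

### 4.5 Proof of Theorem 1 for $a=\infty$

Let $I_\varepsilon=\inf F_\varepsilon$. Apply Lemma 8 with $\gamma_n=g$, and Proposition 10. For the window $\chi^\eta$ they give
$$\limsup_L\int_\Omega e_L(\mu)\le\liminf_\varepsilon I_\varepsilon\le\limsup_\varepsilon I_\varepsilon\le\liminf_L\int_\Omega e_L(\mu)+C\eta|\Omega|.\tag{22}$$
Since $\eta$ is arbitrary, $\lim I_\varepsilon$ exists and is finite. Define $e(t)$ as its value for the unit cube and $\mu_\varepsilon=t$. By Lemma 8, $\limsup_Le_L(t)\le e(t)$ for every window.

Conversely, let $\gamma_n$ be as in Lemma 8, with $\|\gamma_n\|_W<\infty$. We claim that
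$$\liminf_ne^{\gamma_n}(t)\ge e(t).\tag{23}$$
Indeed, for the unit cube and $\mu_\varepsilon=t$, Lemma 7 provides $\varepsilon_n\to0$ and $X_n$ with $\varepsilon_n^dJ_{\gamma_n}(X_n,b_{\varepsilon_n})\le e^{\gamma_n}(t)+1/n$. By Lemma 8 and (22), the left side of (23) is at least $e(t)-C\eta$ for every $\eta$.

By (8), we may take $\gamma_n=g_{L_n}$ in (23), for any window and any $L_n\to\infty$. Hence $e_L\to e$ pointwise. By (12), (22) and dominated convergence, $I_\varepsilon\to\int_\Omega e(\mu)$.

By Lemma 8, every sequence of bounded energy converges to $\mu\,dx$. So the Γ-liminf inequality holds, and almost-minimizers form a recovery sequence. This proves (ii).

The lower bound in (i) follows from Lemma 7. For continuity, let $t_n\to t$. Choose $\varepsilon_n\downarrow0$ such that, in the unit cube with background $t_n$, we have $|I_{\varepsilon_n}-e(t_n)|\le1/n$. The result just proved, applied with $\mu_{\varepsilon_n}=t_n$, gives $e(t_n)\to e(t)$.

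Both constrained infima in (iii) are at least $I_\varepsilon$. Proposition 10 gives the matching upper bound for prescribed intensity. For prescribed cardinality, note that $g\to0$ at infinity, so $\|b_\varepsilon\|_g=o(\varepsilon^{-d})$. Apply Proposition 10 to $(1+\lambda)\mu_\varepsilon$, with $M$ enlarged, and then apply Lemma 11. In both cases let $L\to\infty$ and then $\eta\to0$. ∎

## 5. Riesz kernels

Here $w=|x|^{-s}=v+g$, split as in (2).

### Proof of Corollary 2

(a) Put $\varepsilon=N^{-1/d}$, $X=S/\varepsilon$ and $b=\mu(\varepsilon\,\cdot)$. The expression in braces equals $\varepsilon^{-s}\tilde J(X,b)$, where
$$\tilde J(X,b)=J_g(X,b)-2\sum_{x\in X}v*b(x)+\int b\,(v*b).$$
Since $v\in L^1$, we have $|\tilde J-J_g|\le C(\#X+\varepsilon^{-d})$. By (5), $\varepsilon^d\tilde J$ is bounded above along a sequence exactly when $\varepsilon^dJ_g$ is.

Along such a sequence, $\rho_X^\varepsilon\rightharpoonup\mu\,dx$ and
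$$\varepsilon^d(\tilde J-J_g)\to-\int v\int\mu^2.$$
This follows from (6) after approximating $v$ in $L^1$ by even functions in $C_c$; the approximation error is controlled because $b$ is bounded. By Theorem 1, with or without the constraint,
$$\inf\varepsilon^d\tilde J\to\int\tilde e(\mu),\qquad\tilde e(t)=e(t)-t^2\int v.$$

The unconstrained statement holds for any bounded background. Apply it to constant backgrounds on cubes, and use the scaling identity
$$\tilde J(X,t1_{Q_R})=t^{s/d}\tilde J\big(t^{1/d}X,1_{Q_{t^{1/d}R}}\big).$$
This gives $\tilde e(t)=C_{s,d}t^{1+s/d}$.

(b) For $\#S=N$, the energy minus $N^2(I(\mu)+\int U\mu)$ equals
$$H_w(S)+N\sum_{x\in S}(U(x)-c)+N^2I(\mu).$$
For any finite $S$, this is the expression in braces in (a) plus $N\sum_{x\in S}\zeta(x)$. It does not increase when points with $U\ge c$ are deleted. So the lower bound follows from the unconstrained form of (a) in a large ball. For the upper bound, Lemma 11 lets us choose the $N$-point sets in (a) inside $\{\zeta=0\}$. ∎

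### Proof of Corollary 3

Regard $v$ and $g$ as radial kernels on $\mathbb R^{d'}$ as well. Their integrals below are always taken over $\mathbb R^d$.

Let $\gamma_n$ be the part $1/n<\alpha<1$ of (2), and put $w_n=v+\gamma_n$. The kernel $g-\gamma_n$ is positive definite in every dimension, so
$$J_g(X,b)\ge J_{\gamma_n}(X,b)-(g-\gamma_n)(0)\,\#X.\tag{24}$$
The continuous functions $\hat\gamma_n$ increase to $\hat g$, so (23) applies. Using (24) along a recovery sequence, together with Lemma 7, gives the reverse inequality. Thus
$$e^{\gamma_n}(1)\to e(1).\tag{25}$$

Let $R=(N/\omega)^{1/d}$, and let $b$ be the volume measure of $R\Sigma$, which has mass $N$. By homogeneity, $\gamma*b$ is constant on $R\Sigma$ for every radial $\gamma$. Hence, for $X\subset R\Sigma$ with $\#X=N$,
$$J_\gamma(X,b)=H_{v+\gamma}(X)-N\,\gamma*b.\tag{26}$$

For $x\in\Sigma$, the volume $\mathcal V(\varrho)$ of $\Sigma\cap B(x,\varrho)$ is at most $C\varrho^d$, and it equals $|B_1|\varrho^d(1+O(\varrho))$ as $\varrho\to0$. Consequently $\phi*b\to\int\phi$ for every radial $\phi$ that is continuous off $0$ and has an integrable radially decreasing majorant.

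We claim that
$$\min_{X\subset R\Sigma,\ \#X=N}J_g(X,b)=(e(1)+o(1))N.\tag{27}$$

Fix $\delta\in(0,1)$. Using finitely many small geodesic balls, divide $\Sigma$ into disjoint open pieces $\Sigma_i$, up to a finite union of smooth hypersurfaces. Take the pieces so small that the orthogonal projection $\pi_i$ onto a suitable tangent space satisfies
$$|\pi_ix-\pi_iy|\le|x-y|\le(1+\delta)|\pi_ix-\pi_iy|\quad\text{on }\overline{\Sigma_i}.$$
Put $\Omega_i=\pi_i\Sigma_i$, so that $\sum|\Omega_i|\le\omega$. The image of the volume measure of $\Sigma_i$ has a density $\mu_i$ on $\Omega_i$, with $1\le\mu_i\le(1+\delta)^d$.

*Lower bound in (27).* Split $X$ among the sets $R\overline{\Sigma_i}$, discard the interactions between different parts, and map each part by $(1+\delta)\pi_i$. Since $w_n$ is nonnegative and radially decreasing, this does not increase $H_{w_n}$.

Let $c_0+c_1t$ be an affine minorant of $f_{w_n}$; then $c_0\le0$. By (10),
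$$H_{w_n}(X)\ge\big(c_1+c_0(1+\delta)^d-o(1)\big)N.$$
Letting $\delta\to0$ and optimizing gives $H_{w_n}(X)\ge(f_{w_n}(1)-o(1))N$. By (24) and (26),
$$J_g(X,b)\ge\big(e^{\gamma_n}(1)-(g-\gamma_n)(0)-o(1)\big)N.$$
Now let $n\to\infty$ and use (25).

*Upper bound in (27).* Since $g\to0$ at infinity, $\|b\|_g=o(N)$. Choose $\lambda$ as in Lemma 11. Apply Proposition 10 independently in each $\Omega_i$, with $\varepsilon=1/R$, background $(1+\lambda)\mu_i$, and $M=2^{d+1}+1$. Lift the resulting sets to $R\Sigma_i$. Their union $Z$ has intensity $(1+\lambda)b$, and $\operatorname{Var}\#Z=O(N)$.

Within a piece, lifting does not increase $H_v$. The expected squared $g$-norm is the integral of $g$ against the covariance measure. Since $g$ is Lipschitz, the covariance bounds show that lifting changes these terms by at most $C_L\delta N$ in total, with $C_L$ independent of $\delta$.

Between different pieces, the centered $g$-terms have expectation zero. Since $v\le C|x|^{-d-1/2}$, the expected $v$-terms are at most
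$$CR^{d-1/2}\sum_{i\ne j}\iint_{\Sigma_i\times\Sigma_j}\frac{dx\,dy}{|x-y|^{d+1/2}}=o(N).$$
These integrals are finite because $\operatorname{dist}(x,\Sigma_j)^{-1/2}$ is integrable on $\Sigma_i$.

Lemma 11 now gives
$$\limsup_N\frac{\min J_g}{N}\le\omega^{-1}\sum_i\int_{\Omega_i}e_L(\mu_i)+C\eta+C_L\delta.$$
Let $\delta\to0$, then $L\to\infty$, then $\eta\to0$. This proves (27).

By (26) and (27),
$$\mathcal E_s(N)=R^sN\big(g*b+e(1)+o(1)\big).$$
For $s<d$, we have $g*b=w*b-\int v+o(1)$, which gives the first formula.

For $s=d$, the function $g-\min(1,|x|^{-d})$ is continuous and decays rapidly. Moreover
$$\min(1,|\cdot|^{-d})*b=d\int_{1/R}^\infty\varrho^{-d-1}\mathcal V(\varrho)\,d\varrho=|B_1|\log N+\text{const}+o(1).$$
This gives the second formula. ∎

### Proof of Corollary 4

We first show that $f_{w_n}(1)=\sum_{\Lambda\setminus0}w_n$. The sets $\Lambda\cap Q_R$ give the inequality "$\le$".

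For the converse, take an optimal sequence $P\subset Q_R$ and repeat each $P$ with period $R+\sqrt R$. Since $w_n$ has Gaussian decay, this changes the energy per point by $o(1)$. The densities $t_R$ tend to $1$. Every dilate of $w_n$ is completely monotone in $|x|^2$, so universal optimality bounds the energy per point below by $\sum_{x\in\Lambda\setminus0}w_n(t_R^{-1/d}x)$. This gives "$\ge$".

By Poisson summation over the dual lattice $\Lambda^*$,
$$e^{\gamma_n}(1)=\sum_{\Lambda\setminus0}v+\sum_{\Lambda^*\setminus0}\hat\gamma_n-\gamma_n(0).$$
By (25) and monotone convergence, for $0<s\le d$,
$$e(1)=\sum_{\Lambda\setminus0}v+\sum_{\Lambda^*\setminus0}\hat g-g(0).$$
For $s<d$, we have $\int v=2\pi^{s/2}/\big((d-s)\Gamma(s/2)\big)$. The resulting expression for $C_{s,d}=e(1)-\int v$ is meromorphic in $s$. For $s>d$ it equals $\sum_{\Lambda\setminus0}|x|^{-s}$, again by Poisson summation. It is therefore $\zeta_\Lambda(s)$. ∎

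## References

- [BGHM] C. Beltrán, C. Giannitsi, D. Hardin, R. Matzke, *Asymptotics for Riesz and logarithmic energy on compact submanifolds*, arXiv:2612.00172.
- [BHS] J. Brauchart, D. Hardin, E. Saff, *The next-order term for optimal Riesz and logarithmic energy asymptotics on the sphere*, Contemp. Math. 578 (2012).
- [BM] G. Bouchitté, R. Mahadevan, *Mean field theory for a general class of short-range interaction functionals*, arXiv, October 2023.
- [CKMRV] H. Cohn, A. Kumar, S. Miller, D. Radchenko, M. Viazovska, *Universal optimality of the $E_8$ and Leech lattices and interpolation formulas*, Ann. of Math. 196 (2022).
- [CLY] J. Conlon, E. Lieb, H.-T. Yau, *The $N^{7/5}$ law for charged bosons*, Comm. Math. Phys. 116 (1988).
- [CP1] C. Cotar, M. Petrache, *Next-order asymptotic expansion for $N$-marginal optimal transport with Coulomb and Riesz costs*, Adv. Math. 344 (2019).
- [CP2] C. Cotar, M. Petrache, *Equality of the jellium and uniform electron gas next-order asymptotic terms for Coulomb and Riesz potentials*, arXiv:1707.07664.
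- [HSSS] D. Hardin, E. Saff, B. Simanek, Y. Su, *Next order energy asymptotics for Riesz potentials on flat tori*, Int. Math. Res. Not. (2017).
- [HSV] D. Hardin, E. Saff, O. Vlasiuk, *Asymptotic properties of short-range interaction functionals*, arXiv:2010.11937.
- [JLM] M. Jex, M. Lewin, P. Madsen, *Classical density functional theory: the local density approximation*, arXiv:2310.18028.
- [KS] A. Kuijlaars, E. Saff, *Asymptotics for minimal discrete energy on the sphere*, Trans. Amer. Math. Soc. 350 (1998).
- [Le] M. Lewin, *Coulomb and Riesz gases: the known and the unknown*, J. Math. Phys. 63 (2022).
- [LLS1] M. Lewin, E. Lieb, R. Seiringer, *Statistical mechanics of the uniform electron gas*, J. Éc. polytech. Math. 5 (2018).
- [LLS2] M. Lewin, E. Lieb, R. Seiringer, *Floating Wigner crystal with no boundary charge fluctuations*, arXiv:1905.09138.
- [O] OpenAI, *Universal optimality of the triangular lattice*, preprint, September 2026, github.com/openai/math.
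- [PS] M. Petrache, S. Serfaty, *Next order asymptotics and renormalized energy for Riesz interactions*, J. Inst. Math. Jussieu 16 (2017).
- [R] D. Ruelle, *Statistical Mechanics: Rigorous Results*, Benjamin, 1969.
- [St] S. Steinerberger, *A set of points on the sphere with small Riesz energy*, arXiv:2607.08049.
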